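\documentclass[nopreprintline]{elsarticle}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newdefinition{defin}[thm]{Definition}
\newdefinition{rem}[thm]{Remark}

\newcommand{\FF}[1]{\mathbb F_{#1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\irr}{\textup{Irr}}
\newcommand{\End}{\textup{End}}
\newcommand{\aut}{\textup{Aut}}
\newcommand{\nor}{\vartriangleleft}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}
\begin{frontmatter}
\title{Every finite linear group admits a Brauer induction formula of quasipolynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a complex character of degree $n$ of a finite group. We prove that $\chi$ is an integral combination of characters induced from linear characters of subgroups of index at most $n^{c\log n}$, where $c$ is an absolute constant. The coefficients obey the same bound, and the estimate is sharp apart from the value of $c$. For solvable groups, and more generally for groups not involving a fixed alternating group, the bound is polynomial in $n$. It follows that every coprime linear group has a short orbit on lines over a splitting field, and that every Artin $L$-function is a quotient of products of Hecke $L$-functions of quasipolynomial total degree.
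\end{abstract}
\end{frontmatter}

\section{Introduction}

By Brauer's induction theorem \cite{brauer}, every complex character $\chi$ of a finite group $G$ can be written as
\begin{equation}\label{eq:brauer}
\chi=\sum_i a_i\lambda_i^G,
\end{equation}
where $a_i\in\ZZ$ and $\lambda_i$ is a linear character of a subgroup $H_i\leq G$. We call $\sum_i|a_i|\,|G:H_i|$ the size of this formula, and we write $m(\chi)$ for the least size of a formula for $\chi$. The indices and the coefficients enter quantitative applications of the theorem, so it is natural to ask how large $m(\chi)$ can be in terms of $n=\chi(1)$.

The question is tied to the orbits of linear groups. Suppose that $\chi$ is afforded by a module $V$. Some $\lambda_i^G$ in (\ref{eq:brauer}) has a constituent in common with $\chi$, and then $H_i$ fixes a line of $V$ by Frobenius reciprocity. Hence $G$ has an orbit of length at most $m(\chi)$ on the lines of $V$. Long orbits in the non-modular case are well understood. Z.~Halasi and K.~Podoski \cite{HP} proved that every coprime linear group $G$ has a base of size two, and therefore an orbit of length at least $\sqrt{|G|}$. Here we are concerned with the opposite extreme, and we need more than a single short orbit, since the whole module has to be recovered from subgroups of small index.

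Jordan's theorem gives a bound depending only on $n$. Building on work of B.~Weisfeiler \cite{weisfeiler}, M.~J.~Collins \cite{collins} showed that for $n\geq 71$ a finite subgroup of $GL(n,\CC)$ has an abelian normal subgroup of index at most $(n+1)!$, and that this is best possible. The subgroups in (\ref{eq:brauer}) can be chosen to contain this normal subgroup, which leads to indices of size $\exp(O(n\log n))$. We know of no better general estimate in the literature. Explicit forms of (\ref{eq:brauer}) were found by V.~P.~Snaith \cite{snaith} and R.~Boltje \cite{boltje}, but they are designed to be canonical rather than small. N.~Nikolov and L.~Pyber \cite{NP} proved a Jordan type theorem which produces a proper subgroup of index $O(n^2)$. Lines with short orbits have recently been constructed for algorithmic purposes, by descending through Clifford decompositions, in \cite[Section 3.5.1]{SRG}.

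Our main result reduces the factorial bound to a quasipolynomial one. Logarithms written as $\log$ are to base $2$, and a group is said to involve $A_t$ if it has a section isomorphic to $A_t$.

\begin{thm}\label{thm:main}
Let $\chi$ be a complex character of degree $n$ of a finite group $G$.
\begin{enumerate}
\item We have $m(\chi)\leq n^{c\log n}$, where $c$ is an absolute constant.
\item If $G$ does not involve $A_t$ for some $t\geq 5$, then $m(\chi)\leq n^{c(t)}$, where $c(t)$ depends only on $t$.
\end{enumerate}
\end{thm}

The first bound has the right order of magnitude, even if the coefficients are ignored.

\begin{thm}\label{thm:sharp}
For every $n=2^k$ with $k\geq 1$ there is a finite irreducible group $G\leq GL(n,\CC)$ all of whose orbits on lines have length at least $n^{(\log n)/200}$. In particular, every formula \textup{(\ref{eq:brauer})} for its natural character uses a subgroup of at least this index.
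\end{thm}

Thus the largest value of $\log m(\chi)$ over all characters of degree at most $n$ has order $(\log n)^2$. We have not determined the best constant. The proof of Theorem \ref{thm:main} uses the classification of finite simple groups.

For coprime linear groups we obtain a counterpart of the large orbit theorem of \cite{HP}.

\begin{cor}\label{cor:coprime}
Let $F$ be a field of characteristic $p>0$ and let $G\leq GL(n,F)$ be a finite group of order prime to $p$. Assume that $F$ contains a root of unity of order $\exp(G)$. Then $G$ has an orbit on the lines of $F^n$ of length at most $\min\{n^{c\log n},\,n^{c(t)}\}$, where $t=\max\{p,5\}$.
\end{cor}

Brauer proved his theorem in order to continue Artin $L$-functions meromorphically. Theorem \ref{thm:main} makes this argument quantitative, with no dependence on the Galois group. Below, $d_K$ is the discriminant of $K$ and $N\mathfrak f(\chi)$ is the absolute norm of the Artin conductor.

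\begin{cor}\label{cor:artin}
Let $E/K$ be a Galois extension of number fields and let $\chi$ be a character of degree $n$ of its Galois group. Put $M=n^{c\log n}$ and $Q=|d_K|\,N\mathfrak f(\chi)$. Then
\[
L(s,\chi)=\prod_i L(s,\lambda_i)^{a_i},
\]
where $a_i\in\ZZ$ and $\lambda_i$ is a Hecke character of finite order of an intermediate field $K_i$, with
\[
\sum_i|a_i|\,[K_i:K]\leq M\qquad\textrm{and}\qquad
\prod_i\big(|d_{K_i}|\,N\mathfrak f(\lambda_i)\big)^{|a_i|}\leq Q^M.
\]
Moreover, for an absolute constant $c_0>0$, the function $L(s,\chi)$ has no non-real zero or pole in the region
\[
\mathrm{Re}\,s>1-\frac{c_0}{M^2\,[K:\QQ]\,\ln\big(Q(|\mathrm{Im}\,s|+3)\big)}.
\]
\end{cor}

We divide the problem into cases in the same way as \cite{HP}. Section 2 contains the formal properties of $m$, which take care of reducible and imprimitive groups, and a bound for $m$ that is polynomial in the order of the group. Section 3 treats tensor products and tensor powers. Section 4 deals with almost quasisimple groups, where only the alternating groups are too large for the bound of Section 2. In Section 5 we consider groups of symplectic type, which also provide the examples for Theorem \ref{thm:sharp}. These results are combined by induction in Section 6, where the two corollaries are deduced as well.

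\section{Monomial modules}

From now on, modules are finite dimensional over $\CC$. We write $Z$ for the group of all non-zero scalar transformations, and $\ol G$ for the image of a group $G\leq GL(V)$ in $PGL(V)$.

\begin{defin}
A $G$-module is called monomial if it is a direct sum of lines which are permuted by $G$. The zero module is allowed. If $V$ affords the character $\chi$, we write $m_G(V)$, or simply $m(V)$, for $m(\chi)$.
\end{defin}

The monomial modules are the direct sums of modules induced from one-dimensional modules. Separating the positive and negative terms in (\ref{eq:brauer}), we get
\[
m(V)=\min\{\dim M_0+\dim M_1\mid M_0,M_1\textrm{ monomial},\ V\oplus M_1\simeq M_0\}.
\]
The definition of $m(\chi)$ also makes sense for virtual characters, and $m$ is subadditive on them.

\begin{lem}\label{lem:basic}
Let $G$ and $H$ be finite groups.
\begin{enumerate}
\item For $G$-modules $V$ and $W$ we have $m(V\oplus W)\leq m(V)+m(W)$ and $m(V\otimes W)\leq m(V)m(W)$.
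\item If a $G$-module $V$ is viewed as an $H$-module through a homomorphism $H\to G$, then $m_H(V)\leq m_G(V)$. Equality holds if the homomorphism is surjective.
\item If $H\leq G$ and $V$ is induced from the $H$-module $W$, then $m_G(V)\leq |G:H|\,m_H(W)$.
\item If $G,H\leq GL(V)$ and $G\leq ZH$, then $m_G(V)\leq m_H(V)$.
\end{enumerate}
\end{lem}
\begin{proof}
Direct sums, tensor products, pullbacks and induction all preserve monomial modules. This gives \textit{1}, \textit{3} and the inequality in \textit{2}.

Suppose that $H\to G$ is surjective with kernel $N$, and let $M$ be a monomial $H$-module. The span of each $N$-orbit on the given lines of $M$ has an $N$-fixed subspace of dimension at most one. These fixed subspaces are permuted by $H$, so $C_M(N)$ is a monomial $G$-module. Taking $N$-fixed points in $V\oplus M_1\simeq M_0$ gives $m_G(V)\leq m_H(V)$.

For \textit{4}, consider the group
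\[
X=\{(g,h)\in G\times H\mid gh^{-1}\in Z\}.
\]
Its projection to $G$ is surjective, and $(g,h)\mapsto gh^{-1}$ is a linear character of $X$. The two $X$-module structures on $V$ given by the projections differ by this character. Since a linear character has $m=1$, the claim follows from \textit{1} and \textit{2}.
\end{proof}

Brauer's theorem by itself gives no control of the coefficients. We obtain such control by reducing them modulo $|G|$ and applying Artin's induction formula to the remainder.

\begin{lem}\label{lem:order}
If $\chi\in\irr(G)$, then $m(\chi)\leq |G|^7$.
\end{lem}
\begin{proof}
Let $g=|G|$, where we may assume $g\geq 2$, and let $R$ be the ring of virtual characters of $G$. For $\psi\in R$ put
\[
\|\psi\|=\sum_{\theta\in\irr(G)}|\langle\psi,\theta\rangle|\,\theta(1).
\]
This is a norm on $R$, and on characters it equals the degree.

For a cyclic subgroup $D\leq G$, let $\theta_D$ be the function on $D$ which equals $|D|$ on the generators of $D$ and vanishes elsewhere. Every element of $G$ generates exactly one cyclic subgroup, so $\sum_D\theta_D^G=g\cdot 1_G$. By M\"obius inversion, $\theta_D=\sum_{C\leq D}\mu(|D:C|)\,|C|\,(1_C)^D$. Multiplying by $\psi$, we obtain Artin's formula
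\[
g\psi=\sum_{C\leq D\textrm{ cyclic}}\mu(|D:C|)\,|C|\,(\psi_C)^G.
\]
There are at most $g^2$ pairs $(C,D)$. As $C$ is abelian, $m(\psi_C)\leq\|\psi\|$. Therefore
\begin{equation}\label{eq:artin}
m(g\psi)\leq g^3\|\psi\|\qquad\textrm{for all }\psi\in R.
\end{equation}

By Brauer's theorem, the abelian group $R/gR$ is generated by the images of the characters $\lambda^G$ with $\lambda$ linear. This group has order at most $g^g$, so it is generated by at most $g\log g\leq g^2$ of them. Hence $\chi=\varphi+g\psi$, where $\psi\in R$ and $\varphi$ is a combination of at most $g^2$ characters $\lambda^G$ with coefficients in $\{0,1,\ldots,g-1\}$. Then $m(\varphi)\leq\varphi(1)\leq g^3(g-1)$, and
\[
g\|\psi\|\leq\chi(1)+\varphi(1)\leq g^4.
\]
Now (\ref{eq:artin}) gives $m(\chi)\leq g^4+g^6\leq g^7$.
\end{proof}

\begin{cor}\label{cor:proj}
If $G\leq GL(V)$ is finite and irreducible, then $m_G(V)\leq|\ol G|^{11}$.
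\end{cor}
\begin{proof}
Let $n=\dim V$ and $H=ZG\cap SL(V)$. Then $H$ is irreducible, $|H|=n|\ol G|$ and $G\leq ZH$. Since $G$ spans $\End(V)$, we have $n^2\leq|\ol G|$. Lemmas \ref{lem:basic} and \ref{lem:order} give $m_G(V)\leq(n|\ol G|)^7\leq|\ol G|^{11}$.
\end{proof}

\section{Tensor products and tensor powers}

The tensor factors of a primitive group are in general only projective representations. Part \textit{4} of Lemma \ref{lem:basic} allows us to pass to central extensions at no cost.

\begin{lem}\label{lem:tensor}
Let $G\leq GL(V)$ be finite and let $N\nor G$. Assume that $V$ is a direct sum of $b$ isomorphic irreducible $N$-modules of dimension $a$. Then there are finite groups $G_1\leq GL(V_1)$ and $G_2\leq GL(V_2)$, with $\dim V_1=a$ and $\dim V_2=b$, such that $\ol{G_1}$ and $\ol{G_2}$ are quotients of $G$ and
\[
m_G(V)\leq m_{G_1}(V_1)\,m_{G_2}(V_2).
\]
\end{lem}
\begin{proof}
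Write $V=V_1\otimes V_2$ so that $N$ spans the algebra $\End(V_1)\otimes 1$. Every $g\in G$ normalizes this algebra, and so by the Skolem--Noether theorem $g=g_1\otimes g_2$, where each $g_i\in GL(V_i)$ is unique up to a scalar. We obtain homomorphisms $G\to PGL(V_i)$. Let $G_i$ be the full preimage in $SL(V_i)$ of the image of $G$. Then $G_i$ is finite and $G\leq Z(G_1\otimes G_2)$, so Lemma \ref{lem:basic} applies.
\end{proof}

When the factors are permuted, we have to take a tensor power of a difference of modules equivariantly. For this we use the usual tensor power of a complex, as in Atiyah's construction of power operations \cite{atiyah}.

\begin{thm}\label{thm:power}
Let $H\leq GL(W)$ be finite, let $e\geq 1$, and let $H\wr S_e$ act on $W^{\otimes e}$ in the natural way. Then
\[
m_{H\wr S_e}(W^{\otimes e})\leq m_H(W)^e.
\]
\end{thm}
\begin{proof}
Choose monomial $H$-modules with $W\oplus M_1\simeq M_0$ and $\dim M_0+\dim M_1=m_H(W)$. Let $\mathcal C$ be the complex
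\[
0\longrightarrow M_1\longrightarrow M_0\longrightarrow 0
\]
given by the inclusion, with $M_i$ in degree $i$. Its only homology is $W$, in degree $0$.

The group $H\wr S_e$ acts on the complex $\mathcal C^{\otimes e}$. The base group acts factorwise, and the interchange of two adjacent factors of degrees $i$ and $j$ carries the sign $(-1)^{ij}$. By the K\"unneth formula, the only homology of $\mathcal C^{\otimes e}$ is $W^{\otimes e}$, in degree $0$. No signs occur in this degree, so the action on the homology is the natural one. Let $P_0$ and $P_1$ be the sums of the terms of $\mathcal C^{\otimes e}$ of even and odd degree, respectively. Then
\[
W^{\otimes e}\oplus P_1\simeq P_0.
\]
The tensor products of the lines of $M_0$ and $M_1$ are permuted by $H\wr S_e$, so $P_0$ and $P_1$ are monomial. Their total dimension is $m_H(W)^e$.
\end{proof}

\begin{cor}\label{cor:components}
Let $G\leq GL(V)$ be finite, and let $N$ be an irreducible normal subgroup containing $Z(G)$. Assume that $N/Z(G)\simeq T^e$ is a minimal normal subgroup of $G/Z(G)$, where $T$ is a non-abelian simple group. Then there is a finite group $H\leq GL(W)$ with an irreducible quasisimple normal subgroup $L$ such that
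\[
L/Z(L)\simeq T,\qquad \dim V=(\dim W)^e,\qquad m_G(V)\leq m_H(W)^e.
\]
\end{cor}
\begin{proof}
We have $N=Z(G)L_1\cdots L_e$, where the $L_i$ are pairwise commuting quasisimple groups permuted transitively by $G$. As $N$ is irreducible, $V$ is a tensor product of irreducible $L_i$-modules. Thus the span $\mathcal A_i$ of $L_i$ is a full matrix algebra, and $\End(V)=\mathcal A_1\otimes\cdots\otimes\mathcal A_e$.

Conjugation by suitable elements of $G$ gives algebra isomorphisms $\mathcal A_1\to\mathcal A_i$ carrying $L_1$ onto $L_i$. We may therefore identify $V$ with $W^{\otimes e}$ so that each $L_i$ is the same irreducible group $L\leq SL(W)$, acting on the $i$-th factor. Let $H$ be the normalizer of $L$ in $SL(W)$. It is finite by Schur's lemma.

Let $g\in G$, and let $\sigma$ be the permutation of the tensor factors which moves the $L_i$ in the same way as $g$. Then $\sigma^{-1}g$ normalizes every $L_i$. It acts on $\mathcal A_i$ as conjugation by an element $h_i\in SL(W)$, and necessarily $h_i\in H$. Hence $\sigma^{-1}g$ is a scalar multiple of $h_1\otimes\cdots\otimes h_e$. So, up to scalars, $G$ lies in the image of $H\wr S_e$. The result follows from Lemma \ref{lem:basic} and Theorem \ref{thm:power}.
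\end{proof}

\section{Groups with an irreducible quasisimple normal subgroup}

In most cases the groups of this section are small enough for Corollary \ref{cor:proj}. The exceptions come from modules of small dimension for the symmetric groups, so we begin with these. For a partition $\alpha$ of $k$, let $\alpha'$ be the conjugate partition and let $S^\alpha$ be the corresponding irreducible $S_k$-module.

\begin{lem}\label{lem:specht}
Let $\alpha$ be a partition of $k$ with $\alpha_1\geq\alpha_1'$, and put $j=k-\alpha_1$. Then
\[
\dim S^\alpha\geq 2^{j/2}\qquad\textrm{and}\qquad m(S^\alpha)\leq k^{2j}.
\]
\end{lem}
\begin{proof}
Let $D$ be the maximum of $a+b-1$ over the cells $(a,b)$ of the Young diagram of $\alpha$. For $1\leq i\leq D$, let $s_i\geq 1$ be the number of cells on the antidiagonal $a+b-1=i$. If we fill the antidiagonals one after another, in any order within each of them, we get a standard tableau. Hence
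\[
\dim S^\alpha\geq\prod_{i=1}^D s_i!\geq\prod_{i=1}^D2^{s_i-1}=2^{k-D}.
\]
Take a cell $(a,b)$ with $a+b-1=D$. Since $k\geq ab$, we have
\[
k-D\geq(a-1)(b-1)\geq\min\{a,b\}-1.
\]
Also $\max\{a,b\}\leq\alpha_1$, so
\[
j\leq k-\max\{a,b\}=(k-D)+\min\{a,b\}-1\leq 2(k-D).
\]
This proves the first inequality.

Let $l\leq j+1$ be the number of parts of $\alpha$. By the determinantal formula \cite[2.3.15]{JK}, the character of $S^\alpha$ is
\[
\sum_{w\in S_l}\mathrm{sgn}(w)\,\pi_w,
\]
where $\pi_w$ is the permutation character on the cosets of the Young subgroup with parts $\alpha_i-i+w(i)$, and $\pi_w=0$ if one of these numbers is negative. The first part is at least $\alpha_1$, so $\pi_w(1)\leq k!/\alpha_1!\leq k^j$. The number of terms is $l!\leq(j+1)!\leq k^j$, and the second inequality follows.
\end{proof}

\begin{thm}\label{thm:quasisimple}
Let $G\leq GL(V)$ be a finite group with an irreducible quasisimple normal subgroup $L$. Put $n=\dim V$ and $T=L/Z(L)$. Then $m_G(V)\leq n^{c_1\log n}$ for an absolute constant $c_1$. If $T$ does not involve $A_t$, then $m_G(V)\leq n^{c_1(t)}$.
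\end{thm}
\begin{proof}
We have $n\geq 2$, and $\ol G$ embeds in $\aut(T)$ by Schur's lemma. By Corollary \ref{cor:proj},
\begin{equation}\label{eq:aut}
m_G(V)\leq|\aut(T)|^{11}.
\end{equation}
Any finite set of groups $T$ can therefore be absorbed into the constants. This disposes of the sporadic groups and the Tits group.

\textbf{Case 1 ($T$ is of Lie type).} Let $T$ have untwisted rank $l$ and be defined over $\FF q$. By the lower bounds of V.~Landazuri and G.~M.~Seitz \cite{LS} for the degrees of projective representations, there is an absolute constant $\ve>0$ such that $n\geq q^{\ve l}$. The order formulae give $|\aut(T)|\leq q^{7l^2}$. Hence
\[
|\aut(T)|\leq n^{7l/\ve}\qquad\textrm{and}\qquad l\leq\ve^{-1}\log n.
\]
Together with (\ref{eq:aut}), this proves the first assertion. If $T$ does not involve $A_t$, then $l$ is bounded in terms of $t$, which gives the second.

\textbf{Case 2 ($T=A_k$).} Only finitely many of these groups fail to involve $A_t$, so it remains to prove the first assertion. If $k\leq 4\log n+7$, then $k\leq 11\log n$ and
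\[
|\aut(T)|\leq 2\cdot k!\leq 2^{k^2}\leq n^{121\log n},
\]
so (\ref{eq:aut}) suffices. We may thus assume that
\begin{equation}\label{eq:large}
k>4\log n+7\geq 11.
\end{equation}
Then $L$ is $A_k$ or its double cover, and $\aut(A_k)=S_k$.

Suppose that $L$ is the double cover. Its central involution acts on $V$ as $-1$. Let $a=\lfloor k/2\rfloor$, and let $\tau_1,\ldots,\tau_a$ be lifts of disjoint transpositions to a double cover of $S_k$ containing $L$. The commutator of any two of them is the central involution. Hence the elements $\tau_i\tau_a\in L$ with $i<a$ act on $V$ as pairwise anticommuting matrices. Put $b=\lfloor(a-1)/2\rfloor$. The $4^b$ products of subsets of the first $2b$ of these matrices are linearly independent, because conjugation by these $2b$ matrices multiplies them by distinct systems of signs. So $n\geq 2^b\geq 2^{(k-5)/4}$, contrary to (\ref{eq:large}).

Therefore $L=A_k$, and $V$ is a constituent of the restriction of some $S^\alpha$. We have $\dim S^\alpha\leq 2n$, and after replacing $\alpha$ by $\alpha'$ if necessary, $\alpha_1\geq\alpha_1'$. By Lemma \ref{lem:specht}, $j=k-\alpha_1\leq 2\log n+2$. If $\alpha=\alpha'$, then $2\alpha_1-1\leq k$, so $j\geq(k-1)/2$, again contrary to (\ref{eq:large}).

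Thus $\alpha\neq\alpha'$, and $S^\alpha$ remains irreducible on $A_k$. We can identify $V$ with $S^\alpha$, and now Lemma \ref{lem:specht} gives $j\leq 2\log n$. Every element of $G$ acts on $L$ in the same way as some element of $S_k$. By Schur's lemma, $G$ lies in the image of $S_k$ up to scalars. Moreover, $A_k$ contains an elementary abelian $3$-group of rank $\lfloor k/3\rfloor$, which acts faithfully and diagonalizably on $V$. So $k\leq 3n+2\leq n^3$. By Lemmas \ref{lem:basic} and \ref{lem:specht},
\[
m_G(V)\leq m_{S_k}(S^\alpha)\leq k^{2j}\leq n^{12\log n}.\qedhere
\]
\end{proof}

\section{Normalizers of groups of symplectic type}

\subsection{The upper bound}

\begin{thm}\label{thm:symplectic}
Let $G\leq GL(V)$ be finite with $n=\dim V\geq 2$, and let $N$ be an irreducible normal subgroup containing $Z(G)$. Assume that $\ol N$ is an abelian minimal normal subgroup of $\ol G$. Then $m_G(V)\leq n^{66\log n}$. If $G$ does not involve $A_t$, then $m_G(V)\leq n^{c_2(t)}$.
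\end{thm}
\begin{proof}
The group $\ol N$ is elementary abelian, say of order $r^a$ with $r$ prime. Commutators define a bicharacter $\ol N\times\ol N\to Z$, which is non-degenerate by Schur's lemma. Representatives of the elements of $\ol N$ are therefore eigenvectors for the conjugation action of $N$ on $\End(V)$, with distinct characters. They also span $\End(V)$, so $r^a=n^2$.

If $g\in G$ centralizes $\ol N$, then $x\mapsto[g,x]$ is a linear character of $\ol N$. By non-degeneracy it equals $x\mapsto[y,x]$ for some $y\in N$, and then $g\in Zy$. Hence $\ol G/\ol N$ acts faithfully on $\ol N$. As $a\leq 2\log n$, we get
\[
|\ol G|\leq r^a|GL(a,r)|\leq n^{2+2a}\leq n^{6\log n}.
\]
The first assertion now follows from Corollary \ref{cor:proj}.

Since $\ol N$ is minimal normal, the affine group $\ol N\rtimes(\ol G/\ol N)$ is a primitive permutation group of degree $n^2$. It has the same order and the same composition factors as $\ol G$. By the theorem of L.~Babai, P.~J.~Cameron and P.~P.~P\'alfy \cite{BCP}, a primitive group whose alternating composition factors have bounded degree and whose classical composition factors have bounded dimension has order polynomial in its degree. If $G$ does not involve $A_t$, this bounds $|\ol G|$ by a power of $n$ depending only on $t$, and Corollary \ref{cor:proj} applies again.
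\end{proof}

\subsection{The lower bound}

Our examples are the real Clifford groups (see \cite{NRS}).

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $V$ be the space of complex functions on $\FF 2^k$, so that $\dim V=n=2^k$. Let $R\leq GL(V)$ be generated by the translations and by the operators of multiplication by $(-1)^{x_i}$. This is an irreducible extraspecial group of real orthogonal matrices. Let $G$ be its normalizer in the real orthogonal group. Since $C_G(R)=\{\pm1\}$, the group $G$ is finite.

The normalized Fourier transform $v\mapsto\hat v$ lies in $G$, since it interchanges the two kinds of generators of $R$. Multiplication by $(-1)^{P(x)}$ also lies in $G$ for every polynomial $P$ of degree at most two, because $P(x+a)-P(x)$ is an affine function of $x$.

Let $0\neq v\in V$. The uncertainty principle on $\FF 2^k$ states that
\[
|\mathrm{supp}\,v|\cdot|\mathrm{supp}\,\hat v|\geq 2^k.
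\]
Replacing $v$ by $\hat v$ if necessary, we may assume that $S=\mathrm{supp}\,v$ has at least $2^{k/2}$ elements. The entropy bound for binomial coefficients gives
\[
\sum_{i\leq k/10}\binom ki\leq 2^{0.47k}<|S|.
\]
By the Sauer--Shelah lemma \cite{sauer}, there is a set $I$ of more than $k/10$ coordinates such that the projection of $S$ to $\FF 2^I$ is surjective.

Consider the multilinear polynomials of degree at most two in the variables $x_i$, $i\in I$, with zero constant term. The difference of two distinct such polynomials is not constant on $S$. So the lines spanned by the corresponding vectors $(-1)^Pv$ are pairwise distinct. The orbit of $\langle v\rangle$ thus has length at least
\[
2^{|I|(|I|+1)/2}\geq 2^{k^2/200}=n^{(\log n)/200}.
\]
The last assertion of the theorem follows, since one of the subgroups in any formula (\ref{eq:brauer}) fixes a line of $V$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

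\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove the two parts together. For part \textit{1} let $f(n)=n^{c\log n}$ with $c=\max\{c_1,66\}$. For part \textit{2} let $f(n)=n^{c(t)}$ with $c(t)=\max\{1,c_1(t),c_2(t)\}$. In both cases $f(1)=1$, and for positive integers $a,b$ we have
\begin{equation}\label{eq:f}
a\leq f(a),\qquad f(a)+f(b)\leq f(a+b),\qquad f(a)f(b)\leq f(ab).
\end{equation}
The first two inequalities hold because $f(a)/a$ is non-decreasing on the positive integers. For $t\geq 5$, the property of not involving $A_t$ passes to subgroups, quotients and central extensions. In part \textit{2} it is therefore inherited by every group to which we apply induction.

Let $V$ afford $\chi$. We show that $m_G(V)\leq f(n)$ by induction on $n$. The case $n=1$ is trivial, so let $n\geq 2$. By part \textit{2} of Lemma \ref{lem:basic} we may assume that $G\leq GL(V)$.

If $V$ is reducible, the claim follows from part \textit{1} of Lemma \ref{lem:basic} and (\ref{eq:f}). If $V$ is induced from a subgroup of index $b>1$, then part \textit{3} of that lemma gives
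\[
m_G(V)\leq b\,f(n/b)\leq f(n).
\]
So we may assume that $G$ is irreducible and primitive. In particular, $Z(G)=G\cap Z$ and $\ol G\neq 1$.

Choose $N$ with $Z(G)<N\nor G$ such that $\ol N$ is a minimal normal subgroup of $\ol G$. By Clifford's theorem, $V$ is a direct sum of $b$ isomorphic irreducible $N$-modules of some dimension $a$. As $N$ does not consist of scalars, $a>1$. If also $b>1$, then Lemma \ref{lem:tensor} and induction give
\[
m_G(V)\leq f(a)f(b)\leq f(n).
\]

We are left with the case when $N$ is irreducible. If $\ol N$ is abelian, Theorem \ref{thm:symplectic} applies. Otherwise $\ol N\simeq T^e$ for a non-abelian simple group $T$. With $H\leq GL(W)$ as in Corollary \ref{cor:components}, Theorem \ref{thm:quasisimple} and (\ref{eq:f}) give
\[
m_G(V)\leq m_H(W)^e\leq f(\dim W)^e\leq f(n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coprime}]
Since $p\nmid|G|$, the Brauer character $\chi$ of $F^n$ is an ordinary character of $G$, and $G$ does not involve $A_t$ for $t=\max\{p,5\}$. Take a formula (\ref{eq:brauer}) of size $m(\chi)$. As $\langle\chi,\chi\rangle\neq 0$, some $\lambda_i$ with $a_i\neq 0$ is a constituent of the restriction of $\chi$ to $H_i$. By the assumption on $F$, this character is afforded by a one-dimensional $FH_i$-module, which by Maschke's theorem is a submodule of $F^n$. The orbit of this line has length at most $|G:H_i|\leq m(\chi)$, and Theorem \ref{thm:main} applies.
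\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:artin}]
Replacing $E$ by the fixed field of $\ker\chi$, we may assume that $\chi$ is a faithful character of $G=\mathrm{Gal}(E/K)$. Take a formula (\ref{eq:brauer}) of size at most $M$ with all $a_i\neq 0$, and let $K_i$ be the fixed field of $H_i$. Artin $L$-functions are invariant under induction, and by class field theory each $\lambda_i$ corresponds to a primitive Hecke character of $K_i$. This gives the factorization and the bound on the degrees.

Let $\mathfrak p$ be a prime of $K$, and let $G_0\geq G_1\geq\cdots$ be the ramification groups at a prime of $E$ above it. The exponent of $\mathfrak p$ in the conductor of a $G$-module $U$ is
\[
\sum_{j\geq 0}\frac{|G_j|}{|G_0|}\,\mathrm{codim}\,C_U(G_j).
\]
For the faithful module affording $\chi$, the codimension is at least $1$ whenever $G_j\neq 1$. For any $U$ it is at most $\dim U$, and it is $0$ when $G_j=1$. Hence $\mathfrak f(\lambda_i^G)$ divides $\mathfrak f(\chi)^{[K_i:K]}$. The formula for the conductor of an induced character now gives
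\[
\Delta_i:=|d_{K_i}|\,N\mathfrak f(\lambda_i)=|d_K|^{[K_i:K]}\,N\mathfrak f(\lambda_i^G)\leq Q^{[K_i:K]}.
\]
The bound on the product of the conductors follows.

By the classical zero-free region for Hecke $L$-functions \cite[Theorem 5.35]{IK}, there is an absolute constant $c_0>0$ such that $L(s,\lambda_i)$ has no non-real zero with
\[
\mathrm{Re}\,s>1-\frac{c_0}{[K_i:\QQ]\,\ln\big(\Delta_i(|\mathrm{Im}\,s|+3)\big)}.
\]
Its only possible pole is $s=1$. Since $[K_i:\QQ]\leq M[K:\QQ]$ and $\Delta_i\leq Q^M$, each of these regions contains the one in the statement.
\end{proof}

\end{document}
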